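\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSU}{PSU}\DeclareMathOperator{\PGU}{PGU}
\DeclareMathOperator{\Sz}{Sz}\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\St}{St}
\newcommand{\FF}{\mathbb F}\newcommand{\PP}{\mathbb P^1}

\begin{document}
\title{Exceptional rational functions with non-affine monodromy\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Guralnick, M\"uller and Saxl classified the indecomposable rational functions over number fields which permute the projective line over infinitely many residue fields. They left open the analogous problem over finite fields, where the ramification can be wild. We determine the geometric monodromy groups in every characteristic when the monodromy is not affine, and so in all degrees which are not prime powers. Apart from the degrees $28$ and $45$ known from characteristic $0$, there are exactly seven infinite series. They belong to the groups $\PSL_2(q)$, $\Sz(q)$ and $\PSU_3(q)$ in their defining characteristic. For the last two, the Galois closure is the Suzuki or the Hermitian curve. We also show that the three sporadic prime square degrees of characteristic $0$ remain the only ones prime to the characteristic.
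\end{abstract}

\section{Introduction}

A question of Schur from 1923, answered by Fried \cite{Fried}, asks for the polynomials which are bijective modulo infinitely many primes. We study the version for rational functions, over number fields and finite fields at the same time.

\begin{Definition}
Let $K$ be a number field or a finite field. A separable $f\in K(X)$ of degree $n>1$ is \emph{exceptional} if it permutes $\PP(F)$ for infinitely many residue fields $F$ of $K$, respectively for infinitely many finite extensions $F$ of $K$.
\end{Definition}

Composition factors inherit this property, so we assume that $f$ is indecomposable over $K$. Let $p\ge0$ be the characteristic and $k$ the algebraic closure of $K$. Let $A$ and $G$ be the Galois groups of $f(X)-t$ over $K(t)$ and $k(t)$, acting on the set $\Omega$ of roots, and let $H$ be a point stabilizer in $G$. Then $A$ is primitive, and over $k$ the map $f$ is $Z/H\to Z/G$, where the curve $Z$ is the Galois closure. We write $g$ for the genus of $Z$. In abridged form, the main theorem of \cite{GMS} reads as follows.

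\begin{Theorem}[Guralnick, M\"uller, Saxl]\label{old}
If $K$ is a number field, then either $g\le1$ and $n$ is a prime or the square of a prime, or $n\in\{9,25,121\}$, or $(n,G)$ is $(28,\PSL_2(8))$ or $(45,\PSL_2(9))$.
\end{Theorem}

The proof uses branch cycles, so it carries over to finite fields only for tamely ramified $f$. The general case is posed as a problem in \cite[\S2.8]{GMS}. For \emph{polynomials} with non-affine monodromy, the groups were found in \cite{FGS}, examples in \cite{Mu,CM,LZ}, and the full list in \cite{GZ,GRZ}. That work depends on a totally ramified point. For rational functions, Ding and Zieve \cite{DZ} showed that a degree $n<4096$ which is not a prime power is one of
\[28,\ 45,\ 325,\ 351,\ 496,\ 784,\ 819,\ 1225,\ 1456,\ 2025,\ 3321.\]
Fan has described the functions with $g=0$ \cite{Fan0} and the tame ones with $g=1$ \cite{Fan1}. Our main result puts no restriction on $p$, $n$, $g$ or the ramification.

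\begin{Theorem}\label{main}
Let $f\in K(X)$ be indecomposable and exceptional. Suppose that $A$ is not affine, which is automatic if $n$ is not a prime power. Then one of the following holds, where in (a)--(c) we have $p>0$, and $q=p^a$ and $s$ are powers of $p$.
\begin{itemize}
\item[(a)] $G=\PSL_2(q)$, or possibly $G=\PGL_2(q)$ in (iii) if $r\ne p$, and
\begin{itemize}
\item[(i)] $p\in\{2,3\}$, $a>1$ is odd, $H$ is the normalizer of a nonsplit torus, $n=q(q-1)/2$, and $g=(q-1)(j-1)/2$ for an odd divisor $j$ of $q+1$. The ramification type of $Z\to Z/G$ is $\bigl(\frac{q(q-1)}{p-1},\frac{q+1}{(p-1)j}\bigr)$, or possibly $(q(q-1),2)$ if $p=2$ and $j=q+1$; or
\item[(ii)] $q$ is an odd square, $H$ is the normalizer of a split torus, $n=q(q+1)/2$, and $g=0$; or
\item[(iii)] $q=s^r$ with $s>2$ and $r$ an odd prime not dividing $p^2-1$, $H=G\cap\PGL_2(s)$, $n=q(q^2-1)/(s(s^2-1))$, and $g=0$.
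\end{itemize}
\item[(b)] $p=2$, $a>1$ is odd, $G=\Sz(q)$, $Z$ is the Suzuki curve, and
\begin{itemize}
\item[(i)] $H=C_\nu\rtimes C_4$, where $\nu=q\pm\sqrt{2q}+1$ is divisible by $5$, and $n=q^2(q-1)(q^2+1)/(4\nu)$; or
\item[(ii)] $q=s^3$ with $s>2$, $H=\Sz(s)$, and $n=s^4(s^2+s+1)(s^4-s^2+1)$.
\end{itemize}
\item[(c)] $Z$ is the Hermitian curve of degree $q+1$, and
\begin{itemize}
\item[(i)] $p=2$, $a>1$ is odd, $G=\PSU_3(q)$, $H$ is the stabilizer of an orthogonal frame, and $n=q^3(q-1)(q^2-q+1)/6$; or
\item[(ii)] $p\equiv\pm2\pmod5$, $q=s^5$, $G=\PGU_3(q)$, and $H=\PGU_3(s)$.
\end{itemize}
\item[(d)] $n=28$, $G=\PSL_2(8)$, $g\in\{7,15,43\}$; or $n=45$, $G=\PSL_2(9)$, $g=10$.
\end{itemize}
\end{Theorem}

\begin{Theorem}\label{exist}
For every admissible choice of $q$ and $s$, each of the seven cases in (a)--(c) occurs over a finite field of characteristic $p$.
\end{Theorem}

So the degrees which are not prime powers are now known exactly. In the list of Ding and Zieve, $784$ and $2025$ do not occur and the other nine do. It was expected in \cite[\S2.8]{GMS} that actions on cosets of subfield groups never have genus $0$. The precise exceptions are (a)(iii), (b)(ii) and (c)(ii).

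For the remaining degrees of Theorem \ref{old} we prove

\begin{Theorem}\label{affine}
Let $f\in K(X)$ be indecomposable and exceptional of degree $\ell$ or $\ell^2$, where $\ell\neq p$ is a prime. Then $g\le1$ or $n\in\{9,25,121\}$.
\end{Theorem}

This falls short of a full classification. We do not treat wildly ramified functions of degree $p^e$, or of degree $\ell^e$ with $e\ge3$. Nor do we decide in which small characteristics the sporadic cases exist.

We use the list of exceptional almost simple groups from \cite{GMS}, and thereby the classification of the finite simple groups. In place of branch cycles we use that no constituent of the permutation character occurs in $H^1(Z)$, a point of view found in \cite{Gur}. The main step is to locate many principal series characters in the permutation character. Each gives a cyclic cover with at most two branch points, and a torus of rank at least $2$ has no room for so many such covers. Diagonal actions are excluded by comparing fixed point numbers in two representations.

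The functions with $g=0$ in (a) appear in \cite{Fan0}, and (a)(i) contains the polynomials mentioned above. Genera of quotients of the Suzuki and Hermitian curves are computed in \cite{GKT,MZ1,MZ2}. We have not seen the exceptional functions (b) and (c) in print. However, \cite{GMS} announces a manuscript of Guralnick and Zieve on exceptional rational functions of small genus, which was not available to us and may contain some of them.

\section{Arithmetic--geometric preparation}

\subsection{The character of $H^1$}

Let a finite group $\Gamma$ act faithfully on a smooth projective curve $Z$ of genus $g$ over $k$. For $1\ne y\in\Gamma$ let $i(y)$ be the number of pairs $(z,j)$ with $z\in Z$ and $j\ge0$ such that $y$ lies in the $j$th lower ramification group at $z$. The trace of $y$ on the \'etale cohomology group $H^1(Z)$ is $2-i(y)$, see \cite[VI, \S4]{Serre}. Put
\[\kappa=\kappa(\Gamma)=(2g-2)/|\Gamma|,\qquad \mu(y)=i(y)/|\Gamma|,\qquad h(\chi)=\langle H^1(Z),\chi\rangle.\]
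Then for every character $\chi$ of $\Gamma$,
\begin{equation}\label{h}
h(\chi)=\kappa\chi(1)+2\langle\chi,1\rangle-\sum_{y\ne1}\mu(y)\chi(y).
\end{equation}
We use the following standard facts freely.
\begin{itemize}
\item The number $h(\chi)$ is unchanged by induction and inflation, and $h(1_S^\Gamma)$ is twice the genus of $Z/S$.
\item The character of $H^1(Z)$ is rational valued. The cup product is alternating, so orthogonal irreducible characters have even multiplicity.
\item If $\Gamma$ is nonabelian simple, then $g\ne1$, and $\Gamma$ is faithful on $H^1(Z)$ unless $g=0$.
\item If $N\trianglelefteq\Gamma$, with $\Gamma/N$ acting on $Z/N$, then $\sum_{1\ne y\in N}\mu(y)=\kappa(\Gamma)-\kappa(\Gamma/N)$. So $\kappa$ does not increase on passing to a quotient. On passing to a subgroup it is multiplied by the index.
\item For a branch point $\beta$ with inertia group $I$ put $\delta_\beta=\sum_{j\ge0}(|I_j|-1)/|I|$. Then $\sum_\beta\delta_\beta=\sum_{y\neq1}\mu(y)=\kappa+2-2g(Z/\Gamma)$.
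\end{itemize}

\begin{Lemma}\label{linear}
Let $\theta\ne1$ be a linear character of $B\le\Gamma$ with $h(\theta)=0$. Then the cover $Z/\ker\theta\to Z/B$ is of one of three kinds:
\begin{itemize}
\item[(E)] an unramified cover of a curve of genus $1$;
\item[(T)] a tame cover of $\PP$ with two branch points, both totally ramified;
\item[(W)] a cover of $\PP$ of degree $p$ with one branch point.
\end{itemize}
The two curves have the same genus, so $h(\theta^j)=0$ whenever $\theta^j\ne1$.
\end{Lemma}

\begin{proof}
By \eqref{h} for $B$, the number $h(\theta)$ is $2g(Z/B)-2$ plus the degree of the Artin conductor of $\theta$. A tame branch point contributes $1$ and a wild one at least $2$. A character of order divisible by $p^2$ which is ramified at only one point of $\PP$ has conductor greater than $2$.
\end{proof}

\begin{Lemma}\label{delta}
Let $I=P\rtimes C$ be the inertia group at $\beta$, with wild part $P\ne1$.
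\begin{itemize}
\item[(a)] If $C$ induces at most $c$ automorphisms of $P$, then $\delta_\beta\ge1+\frac{|P|-2}{|P|\min(c,|P|-1)}$.
\item[(b)] If $C=1$, then $\delta_\beta\ge4/3$, or $p=2$ and $\delta_\beta=1$. If moreover $P$ is an elementary abelian $2$-group, then $\delta_\beta$ is a sum of numbers $2-2^{1-j}$ with $j\ge1$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $j$ be the first positive lower jump. Then $C$ acts on $I_j/I_{j+1}$ by the $j$th power of a faithful character. This action has order $c'\le\min(c,|P|-1)$, and $j\ge|C|/c'$. Now (a) follows from $\delta_\beta\ge1+(j(|P|-1)-1)/|I|$. For (b), use (a) and the fact that the upper jumps of an elementary abelian $2$-extension are odd integers.
\end{proof}

\subsection{Products}

The next lemma replaces \cite[Lemma 4.5]{GMS} in the presence of wild ramification.

\begin{Lemma}\label{compare}
Let $\chi_1,\chi_2$ be real characters of $\Gamma$ whose kernels $N_1,N_2$ intersect trivially. Suppose that $\chi_1$, $\chi_2$ and $\chi_1\chi_2$ have no trivial constituent, and that $h(\chi_1\chi_2)=0$. Suppose that $-\varepsilon\le\chi_i(y)/\chi_i(1)\le\rho_i$ for $y\notin N_i$, where $0<\varepsilon\le\rho_i\le\rho<1$. Put $\kappa_i=\kappa(\Gamma/N_i)$. Then for some $i$,
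\[(1-\rho)\kappa+(\rho+\varepsilon)\kappa_i\le\frac{2\varepsilon\rho_i}{1-\rho_i},
\qquad\text{and hence}\qquad \kappa_i\le\frac{2\rho}{1-\rho}\cdot\frac{\varepsilon}{1+\varepsilon}.\]
\end{Lemma}

\begin{proof}
Put $r_i=\chi_i/\chi_i(1)$ and $\eta_i=h(\chi_i)/\chi_i(1)$, say with $\eta_2\le\eta_1$. By \eqref{h} we have $\sum\mu r_i=\kappa-\eta_i$, $\sum\mu r_1r_2=\kappa$ and $\sum\mu\le\kappa+2$. So $F=(r_1+\varepsilon)(\rho_2-r_2)$ satisfies
\[\textstyle\sum\mu F\le2\varepsilon\rho_2-(1-\rho_2)(1+\varepsilon)\kappa.\]
On the other hand, $F\ge0$ outside $N_2$, and $F\ge-(\rho+\varepsilon)(1-\rho_2)$ on $N_2\setminus\{1\}$. The latter set has mass $\kappa-\kappa_2$. This gives the first inequality, and the second follows from $\kappa\ge\kappa_2$.
\end{proof}

\begin{Lemma}\label{two}
Let $\Gamma=L\times L$ with $L$ nonabelian simple. Then $g-1\ge|L|/4$. If $Z/(1\times L)$ has positive genus, then $g-1\ge|L|$.
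\end{Lemma}

\begin{proof}
The quotient has genus $0$ or at least $2$. If it is $\PP$, then the branch locus of $Z\to\PP$ is nonempty and $L$-invariant, so it has at least $5$ points. Apply the Riemann--Hurwitz formula.
\end{proof}

\section{Group theoretic exceptionality}

\subsection{Primitive groups}

Call a coset of a transitive normal subgroup \emph{exceptional} if each of its elements has exactly one fixed point. The average number of fixed points on such a coset is $1$, so it suffices that each element has at least one. The function $f$ is exceptional if and only if $A$ contains an exceptional coset $xG$ \cite[\S\S2.7, 2.8, Lemma 3.3]{GMS}. Note that
\begin{equation}\label{cent}
\text{an element centralized by a member of $xG$ has a fixed point.}
\end{equation}
In particular, if a member of $xG$ fixes a conjugacy class of a subgroup of $G$, then the elements of that class have fixed points.

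\begin{Lemma}\label{ONS}
Suppose that $A$ is not affine. Then $\Omega=\Delta^u$ and $A\le A_1\wr S_u$ with $u\ge1$, where $A_1$ is primitive on $\Delta$ with socle $L^t$, $L$ is nonabelian simple, and $L^{tu}$ is a minimal normal subgroup of $A$ contained in $G$. The group $A_1$ contains an exceptional coset of $L^t$. If $t>1$, then $t\ge3$, $\Delta$ is the coset space of the diagonal of $L^t$, the stabilizer in $A$ of a coordinate is primitive on its $t$ simple factors, and $G$ is intransitive on the $tu$ simple factors.
\end{Lemma}

\begin{proof}
By \cite[Lemma 3.23]{GMS}, $A$ has no regular normal subgroup. The O'Nan--Scott theorem gives the stated structure, with $A_1$ almost simple or of simple diagonal type. If $x$ has a cycle of length $c$ through the first coordinate, then the elements $(xl)^c$, with $l$ in the first copy of $L^t$, induce a full coset of $L^t$ on $\Delta$. They all have fixed points, so this coset is exceptional.

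If $t=2$, then $\Delta=L$, and the stabilizer of $1$ acts by automorphisms and anti-automorphisms. Since $L$ has an $\Aut(L)$-invariant class of involutions \cite[Lemma 12.1]{FGS}, each coset of $L^2$ contains an element with two fixed points. So $t\ne2$. If $t>1$, then the simple factors are semiregular. No automorphism of $L$ is fixed point free \cite[Proposition 3.22]{GMS}, so by \eqref{cent} no member of $xG$ normalizes a simple factor. Hence $G$ is intransitive on them.
\end{proof}

For $t=1$ let $R$ be a point stabilizer of $L$ on $\Delta$. We quote \cite[Theorem 1.5]{GMS}.

\begin{Theorem}\label{list}
If $t=1$, then $L$ is of Lie type over $\FF_q$, $q=p_0^a$, and one of the following holds.
\begin{itemize}
\item[(1)] $L=\PSL_2(q)$, $p_0\le3$, $a>1$ is odd, and $R$ is the normalizer of a nonsplit torus.
\item[(2)] $L=\PSL_2(q)$, $q$ is an odd square, and $R$ is the normalizer of a split torus.
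\item[(3)] $L=\Sz(q)$, and $R$ is the normalizer of a Sylow $5$-subgroup.
\item[(4)] $L=\PSU_3(q)$, $p_0=2$, $a>1$ is odd, and $R$ is the stabilizer of an orthogonal frame.
\item[(5)] $q=s^r$ for an odd prime $r$, and $R$ is the centralizer of a field automorphism $\sigma$ of order $r$. Here $s>2$ and $r\nmid p_0^2-1$ for $\PSL_2$; $s>2$ and $r\ne5$ for $\Sz$; $r\nmid p_0(p_0^2-1)$ for $\PSU_3$; and $r\ne3,7$ for ${}^2G_2$. In rank at least $2$, we have $r\ne p_0$, and $L$ has no $\Aut(L)$-invariant class of elements of order $r$.
\end{itemize}
\end{Theorem}

\subsection{Principal series characters}\label{ps}

Let $(L,R)$ be as in Theorem \ref{list}. Write $L^*$ for the group of inner-diagonal automorphisms, $d=|L^*:L|$, $R^*=N_{L^*}(R)$, and $\Phi$ for the cyclic group of field automorphisms. In case (5), $\sigma$ centralizes $R^*$.

Let $L\le\Gamma\le\Aut(L)$ act on $\Delta$ with permutation character $\pi_\Delta$. We do not assume here that $\Gamma$ has an exceptional coset. Put $\Gamma_0=\Gamma\cap L^*$ and $O=\Gamma/\Gamma_0$. Let $B=UT$ be a Borel subgroup of $\Gamma_0$ and $W$ the Weyl group, so that $W\rtimes O$ acts on $T$.

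We view characters $\theta$ of $T$ as characters of $B$. Call $\theta$ \emph{visible} if every constituent of the induced character $\theta^\Gamma$ occurs in $\pi_\Delta-1$. If $\theta$ has trivial stabilizer in $W\rtimes O$, then $\theta^\Gamma$ is irreducible. If in addition $\theta$ is trivial on the stabilizer in $B$ of some point of $\Delta$, then $\theta$ is visible by Mackey's formula.

\begin{Lemma}\label{rankone}
Let $L$ have rank $1$, and exclude $q=9,25$ in case (2). Let $\theta$ be a character of the cyclic group $T^*$, the torus in a Borel subgroup of $L^*$. Assume that its kernel has order $2$ in cases (1) and (2) with $q$ odd, and is trivial otherwise. Let $M$ be the order of $\theta$ on $T\cap L$. Then $\Phi$ acts faithfully on the cyclic group $(T\cap L)/(\ker\theta\cap L)$, no element of $\Phi$ inverts it, and $\theta|_T$ is visible.
\end{Lemma}

\begin{proof}
We have $T^*\cong F^\times$ and $\Phi=\Aut(F)$, where $F=\FF_{q^2}$ for $\PSU_3(q)$ and $F=\FF_q$ otherwise. Further $M=(q-1)/4$ in case (2), and $M=(|F|-1)/d$ otherwise. So $M>|F|^{1/2}+1$, which gives the first two claims. The Weyl group acts by the exponent $-1$ or $-q$. Thus $\theta$ has trivial stabilizer in $W\times\Phi$, even after restriction to $T\cap L$.

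It remains to find a point of $\Gamma_0/B$ whose stabilizer in $R^*$ is a $p_0$-group, or has order $2$ in cases (1) and (2). In those two cases this is clear. In (3), $|R|$ is prime to $q-1$. In (4), take an isotropic point with no coordinate zero. No nontrivial diagonal element fixes it. An element permuting the frame cyclically has order $3$ and distinct eigenvalues, so it fixes no isotropic point. In (5) for $\PSL_2$ and $\Sz$, take a point moved by $\sigma$. Its stabilizer in $R^*$ fixes $r\ge3$ points, so it is trivial. In (5) for $\PSU_3$ and ${}^2G_2$ we have $r\ge5$. A nontrivial element fixes at most $q+1$ of the $q^3+1$ points, and $|R^*|(q+1)<s^8(q+1)<q^3$.
\end{proof}

For $m\mid q-1$ let $\Lambda_m$ be the group of characters of $T$ of order dividing $m$. If $m$ is prime to $6d|W|$, this is the reflection representation of $W$ over $\mathbb Z/m$.

\begin{Lemma}\label{higher}
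Let $L$ have rank at least $2$. Then there is a prime $\ell\ge7$ with $\ell\mid q-1$ and $\ell\nmid d|W|$, and a plane in $\Lambda_\ell$ in which four lines are generated by powers of visible characters.
\end{Lemma}

\begin{proof}
Call $\Symp_4(2^a)$, $G_2(3^a)$, $F_4(2^a)$ and ${}^2F_4(2^a)$ \emph{special}, and let $h_0$ be the Coxeter number of the algebraic group. The primes $r$ allowed in (5) are listed in \cite[Lemma 3.16 and Table 1]{GMS}. With Fermat's theorem that list gives the following.
\begin{itemize}
\item We have $r\nmid(p_0-1)|W|$, and $r=3$ only for $\Symp_4(2^a)$.
\item For special $L$ with $p_0=2$ we have $r\ne5$.
\item For non-special $L$, either $h_0\le r+1$, or $r\ge11$ and $h_0\le30$.
\end{itemize}
Let $r^v$ be the $r$-part of $a$, and put $m=(p_0^{r^v}-1)/(p_0^{r^{v-1}}-1)\ge2^r-1$. Modulo each prime divisor of $m$ the order of $p_0$ is $r^v$. So these primes exceed $2r$ and do not divide $6d|W||C_T(\sigma)|$. Let $\ell$ be one of them.

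Let $W_1$ be $W$ extended by the diagram automorphisms if $L$ is untwisted and not special. If $L$ is untwisted and special with $a$ odd, let $W_1=W\langle\tau\rangle$, where $\tau$ is the involutory graph-field automorphism. Otherwise let $W_1=W$. Every element of prime order in $W\rtimes O$ lies in $W_1\times\Phi$.

\emph{Step 1: if $\xi\in\Lambda_m$ has trivial stabilizer in $W_1$, then $\xi$ is a power of a visible character.} We choose a character $\eta$ of $T$ of order prime to $m$, trivial on $C_T(\sigma)$, and moved by all elements of $\Phi$ of prime order other than $r$. If $|\Phi|=r^v$, take $\eta=1$. Otherwise let the order of $\eta$ be a primitive prime divisor of $p_0^{|\Phi|}-1$, or $3$ if $L=\Symp_4(64)$.

Suppose that $(w,\varphi)\in W_1\times\Phi$ has prime order and fixes $\xi\eta$. If the order is $r$, then $w=1$, but $\varphi$ fixes no nontrivial element of $\Lambda_m$. If it is not $r$, then $\varphi$ is trivial on $\Lambda_m$, so $w=1$, but $\varphi$ moves $\eta$. Hence $\xi\eta$ has trivial stabilizer. It is trivial on $B\cap R^*$, so it is visible.

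\emph{Step 2: $L$ is not special.} Let $\nu_0$ be the sum of the fundamental weights. Choose a weight $\varpi$ whose pairings with the coroots are at most $2$, as follows. For untwisted $L$ it is a fundamental weight, moved by the diagram symmetry if there is one. For twisted $L$ it is the sum over an orbit of fundamental weights. Put $\nu_j=\nu_0+j\varpi$ for $1\le j\le4$. For untwisted $D_4$ take instead $\nu_j=\nu_0+(j+1)\varpi+\varpi'$, with two different minuscule weights $\varpi,\varpi'$.

The $\nu_j$ have trivial stabilizer in $W_1$. Their pairings with the coroots are at most $h_0+7<m/2$ in absolute value, so the stabilizers remain trivial modulo $m$. Modulo $\ell$ they span four lines in a plane.

\emph{Step 3: $L$ is special and $m\ne7$.} Then $m\ge73$, with $m\ge127$ for $F_4$, and $\ell\ge11$. A vector of $\Lambda_m$ with nontrivial stabilizer is fixed by a reflection of $W$ or by an involution in $W_1\setminus W$. The latter have trace $0$. So the proportion of such vectors is at most $12/m$ in rank $2$, and at most $24/m+1152/m^2$ for $F_4$. This is less than $1/3$. By Step 1, more than half of the lines of $\Lambda_\ell$ are as required, and some plane contains four of them.

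\emph{Step 4: $m=7$.} Now $L=\Symp_4(2^a)$. Four of the eight lines of $\Lambda_7$ are not reflecting lines of $W$. Let $\xi$ generate one of them. Its stabilizer in $W_1$ has order at most $2$, and is trivial if $a$ is even. If $a>3$ is odd, choose $\eta$ in Step 1 so that it is not fixed by an involution which fixes $\xi$.

This leaves $L=\Symp_4(8)$ and $\tau\in\Gamma$, where the character $\chi=\xi^L$ of degree $5265$ extends to $L\langle\tau\rangle$. We must show that each extension $\hat\chi$ has nonzero sum over $R\langle\tau\rangle$, where $R=\Symp_4(2)$. As $7\nmid|R|$, $\chi$ agrees on $R$ with the permutation character on flags. The $30$ root elements of $R$ each fix at least $81$ flags, so the sum over $R$ is at least $5265+30\cdot81=7695$.

The three conjugates of $\hat\chi$ under $\sigma$ differ on $L$ and agree on $R\tau$. So $|\hat\chi(y)|^2\le|C_L(y)|/3$ for $y\in R\tau$. By Shintani descent, $|C_L(y)|=|\Sz(8)|=29120$ for the $36$ involutions in $R\tau$, and $|C_L(y)|\le64$ for the other $684$ elements. The sum over $R\tau$ therefore has absolute value less than $36\cdot99+684\cdot5<7695$.
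\end{proof}

\section{Genus $0$ condition}

Until Section \ref{aff} we are in the situation of Lemma \ref{ONS}. Let $\pi$ be the permutation character of $G$ on $\Omega$, so $h(\pi)=0$. For a nonempty set $S$ of coordinates, let $\chi_S$ be the character of the setwise stabilizer $G_S$ on the tensor product of the modules $\pi_\Delta-1$ over $S$. Its induction to $G$ is part of $\pi$, so
\begin{equation}\label{S}
h(\chi_S)=0.
\end{equation}

\subsection{Diagonal action}

\begin{Proposition}
We have $t=1$.
\end{Proposition}

\begin{proof}
Suppose that $t\ge3$. We use that $|\Out(L)|$ is less than the index of any proper subgroup of $L$, as the tables in \cite[Chapter 5]{KL} show. In particular $|\Out(L)|<|L|/6$.

First let $G$ be transitive on the $u$ coordinates. The stabilizer of a coordinate is intransitive on its $t$ factors and normal in a primitive group, so it normalizes each factor. Let $\Gamma=L^3.O$, with $O\le\Out(L)$, be the group it induces on three of them.

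Let $f_{123}$ and $f_{12}$ be the proportions of fixed points on the coset spaces of the diagonals in $L^3$ and $L^2$. Let $c$ be the least index $|L:C_L(\alpha)|$ for $1\ne\alpha\in L.O$. An element with $f_{123}\ne0$ is conjugate to some $(\alpha,\alpha,\alpha)$, so $cf_{123}\le f_{12}$ on $\Gamma\setminus\{1\}$. Let $g_0$ be the genus of the quotient curve by $\Gamma$. By \eqref{S} and \eqref{h},
\[c\Bigl(\kappa+\frac{2-2g_0}{|L|^2}\Bigr)\le\kappa+\frac{2-2g_0}{|L|},\qquad\text{so}\qquad\kappa<\frac2{(c-1)|L|}.\]
Hence the curve belonging to the quotient $L^2.O$ has genus less than $1+|L||O|/(c-1)\le1+|L|$. By Lemma \ref{two}, $L.O$ acts faithfully on $\PP$. By Dickson's list of the finite subgroups of $\PGL_2(k)$, we get $|O|\le2$ and $c\ge10$. So that genus is less than $1+|L|/4$, contrary to Lemma \ref{two}.

Now let $G$ have several orbits on the coordinates, all of length $v$. Two of them give $G$-sets $\Omega_1,\Omega_2$ of size $m=|L|^{(t-1)v}$. An element $y$ acting nontrivially on $\Omega_i$ fails to centralize some simple factor $L_j$ acting there. A product of two factors is semiregular, so $y$ has at most $|C_{L_j}(y)|\le|L|/5$ fixed points in each $L_j$-orbit. Apply Lemma \ref{compare} to the two deleted permutation characters, with $\rho_i=\rho=1/5$ and $\varepsilon=1/(m-1)$. It gives $\kappa_i\le1/(2m)$.

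On the other hand, the subgroup normalizing two given factors of one coordinate has index at most $vt(t-1)$. It induces a group of order at most $|L|^2|\Out(L)|$ on their product. So Lemma \ref{two} gives $\kappa_i\ge1/(2vt(t-1)|L||\Out(L)|)$. Thus $|L|^{(t-1)v-2}<vt(t-1)/6$, which is false.
\end{proof}

\subsection{Groups of rank at least $2$}

\begin{Lemma}\label{four}
Let $\Gamma_0$ lie between $L$ and $L^*$ with $L$ of rank at least $2$, or between $L\times L$ and $L^*\times L^*$ with $L$ of rank $1$. Let $B=UT$ be a Borel subgroup and $W$ the Weyl group. Let $\ell\ge7$ be a prime dividing $q-1$ but not $d|W|$. If $\Gamma_0$ acts faithfully on a curve $Z$, then no plane $\Pi\le\Lambda_\ell$ contains four lines generated by characters with $h=0$.
\end{Lemma}

\begin{proof}
Suppose otherwise, and apply Lemma \ref{linear}.

If $Z/B$ has genus $1$, then all of $\Pi$ is unramified. Let $P>B$ be a minimal parabolic subgroup. The characters in $\Lambda_\ell$ which extend to $P$ form a hyperplane, so some $1\ne\lambda\in\Pi$ extends. Since $|P:B|\equiv2\pmod\ell$, each fiber of $Z/B\to Z/P$ contains a point with ramification index prime to $\ell$. Hence $\lambda$ is unramified over $Z/P$, and $Z/P$ has genus $1$. A separable cover of genus $1$ curves is Galois, but $B$ is not normal in $P$.

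So $Z/B=\PP$. Let $\Sigma$ be the set of points at which some member of $\Pi$ ramifies. At each of them at least three of the four lines ramify. If $\ell\ne p$, then $3|\Sigma|\le8$. This is impossible, as tame covers of $\PP$ with two branch points are cyclic.

Hence $\ell=p$ and $3|\Sigma|\le4$, so $\Sigma$ is a single point $\beta$. Characters conjugate under $W$ induce the same character of $\Gamma_0$, so each $\Pi^w$ also has a single branch point. A plane meets its image under a reflection nontrivially, so this point is always $\beta$. The planes $\Pi^w$ span $\Lambda_\ell$. Therefore the Sylow $\ell$-subgroup $T_\ell$ of $T$ fixes a point $z\in Z$, and all its fixed points lie above $\beta$.

Now $T_\ell$ is a Sylow subgroup of $\Gamma_0$, and its normalizer $N$ satisfies $N\cap B=T$ and $N/T=W$. The inertia group $I$ of $z$ lies in $N$, and $I/T_\ell$ is cyclic. From $Nz\subseteq Bz$ we get $N=TI$. So $W$ is cyclic, a contradiction.
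\end{proof}

Let $\Gamma$ be the group induced on $\Delta$ by the stabilizer in $G$ of a coordinate. By \eqref{S}, visible characters have $h=0$. So Lemmas \ref{linear}, \ref{higher} and \ref{four} give

\begin{Proposition}
The group $L$ has rank $1$.
\end{Proposition}

From now on note that, outside case (2), $a$ has an odd prime divisor. So by Zsigmondy's theorem $q-1$ has a prime divisor $\ell\ge7$.

\subsection{Almost simple groups of rank $1$}

\begin{Proposition}\label{inner}
Let $\Gamma$ be as in Section \ref{ps}, with $L$ of rank $1$. Suppose that $\Gamma$ has an exceptional coset $x\Gamma$ on $\Delta$, and acts faithfully on a curve $Z$ with $h(\pi_\Delta-1)=0$. Then $\Gamma\le L^*$. Moreover $\Gamma=L$ in cases (1)--(4), and in case (5) if $r=p_0$.
\end{Proposition}

\begin{proof}
We first draw consequences from \eqref{cent}.
\begin{itemize}
\item The group $L^*$ fixes all semisimple classes of $L$, and $R$ misses some of them. So $x\Gamma\cap L^*=\emptyset$.
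\item In cases (1) and (2) with $q$ odd, $|R|$ is prime to $q$. So all of $x\Gamma$ interchanges the two unipotent classes, and $\Gamma_0=L$.
\item In case (4), $R$ has no element of order $4$. The group $\Out(L)$ acts as $S_3$ on the three classes of such elements, with $L^*/L$ transitive. So $x\Gamma$ acts by $3$-cycles and $\Gamma$ acts trivially. Hence $\Gamma_0=L$, and $x$ has odd order modulo $L^*$.
\item If $r=p_0$ in case (5), then $L=\PSL_2(q)$. There is $\alpha\in\FF_q\setminus\FF_s$ with $\alpha^{p_0}-\alpha\in\FF_s$. The field automorphisms fix the base point of $\Delta$ and its image under translation by $\alpha$. So $x\Gamma$ contains none of them, and $\Gamma_0=L$.
\end{itemize}

Suppose that $O$ contains an element $\varphi$ of prime order $c$. We claim that $c=a$. Then $x\Gamma$ meets $L^*$, a contradiction. (The only unitary group that will survive below is $\PSU_3(8)$, where we use that $x$ has odd order modulo $L^*$.)

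The claim is clear for $q=9,25$. Otherwise take $\theta$, $M$ and $F$ from Lemma \ref{rankone}. The cyclic group $B/\ker\theta$ acts faithfully on the curve $Z/\ker\theta$ and is normalized by a lift of $\varphi$. We go through the cases of Lemma \ref{linear}.

In case (T), the normalizer of this group in $\PGL_2(k)$ acts on it by $\pm1$, contrary to Lemma \ref{rankone}.

In case (W), $M$ is prime. Then $L$ is not unitary, $M=2^a-1$ or $(3^a-1)/2$, and $a$ is prime.

In case (E), $B/\ker\theta$ consists of translations. The linear part of $\varphi$ is an automorphism of order $c$ of an elliptic curve, and it is not $-1$. So $c=3$ and $1+\varphi+\varphi^2=0$. Writing $|F|=Q^3$, we get $M\mid1+Q+Q^2$. By the values of $M$, this forces $q=8$ or $27$, with $q=8$ if $L$ is unitary.
\end{proof}

For the rest of this subsection let $u=1$, so $G=\Gamma\le L^*$. The Steinberg character is $\St=1_B^G-1$. We use the character tables in \cite{Dor,Suz,SF}, and \cite{Ward} for the structure of the Ree groups.

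\subsubsection{$L=\PSL_2(q)$}

Let $S$ be a nonsplit torus of $G$. Write $\chi_\theta$ and $\chi_\phi$ for the characters of degree $q+1$ and $q-1$ attached to characters $\theta\ne1$ of $T$ and $\phi\ne1$ of $S$. Their values on nontrivial elements are as follows.
\[\begin{array}{c|ccc}
&\text{unipotent}&T&S\\\hline
\St&0&1&-1\\
\chi_\theta&1&\theta+\bar\theta&0\\
\chi_\phi&-1&0&-\phi-\bar\phi
\end{array}\]
If $G=L$ and $\theta$ or $\phi$ has order $2$, the character splits into two halves. These are interchanged by $R^*$, so both occur in $\pi$ if one does. All real irreducible characters of $L$ are orthogonal. Since $q\ge8$, $g=0$ implies $p=p_0$.

\paragraph{Case (5).} We have $2(|H|-1)<q-1$, where for $r=3$ we use that $r=p_0$ and so $G=L$. Hence every nonlinear irreducible character has positive sum over $H$ and occurs in $\pi$. Thus $L$ is trivial on $H^1(Z)$, and $g=0$. This is (a)(iii).

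\paragraph{Case (2).} Every element of $H$ is conjugate into $T$, so all $\chi_\phi$ occur in $\pi$. On $G/B$ the group $H$ is intransitive and has a point stabilizer of order $2$. So $\St$ occurs, as does $\chi_\theta$ whenever $\theta$ is trivial on the involution of $T$.

Hence $H^1(Z)=2\psi$, where $\psi$ is a sum of the remaining $\chi_\theta$. These are irreducible, as $4$ divides $|T|$. From $i\ge0$ we get $\psi(y)\le1$ for $y\ne1$. If $\psi\ne0$, the unipotent elements show that $\psi=\chi_\theta$, and then $T$ shows that $\theta$ is faithful. Rationality gives $|T|=4$. So either $g=0$, or $q=9$ and $g=10$. This is (a)(ii) or (d).

\paragraph{Case (1).} The point stabilizers of $H$ on $G/B$ are $p_0$-groups, so all $\chi_\theta$ occur in $\pi$. If $p_0=3$, then $|S|\equiv2\pmod4$ and $\langle\pi,\chi_\phi\rangle=1-\phi(\iota)$, where $\iota$ is the involution of $S$. So for both values of $p_0$,
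\[H^1(Z)=2\Bigl(b\St+\sum m_\phi\chi_\phi\Bigr),\]
where the $\phi$ have odd order. On $T\setminus\{1\}$ we have $i=2-2b$, so $b\le1$. On $S\setminus\{1\}$ we have $i=2\alpha$, where $\alpha=1+b+\sum m_\phi(\phi+\bar\phi)$.

As a rational character of a cyclic group, $\alpha=\sum_{J\le S}a_J1_J^S$ with $a_J\in\mathbb Z$. Here $a_1\ge0$, since it is the multiplicity of a faithful linear character. For $J\ne1$, the definition of $i$ shows that $2a_J|S:J|$ counts the pairs $(z,j)$ whose ramification group meets $S$ in $J$. So $a_J\ge0$ for all $J$. Since $\sum a_J=1+b$, the character $\alpha$ is a sum of $1+b$ characters $1_J^S$. Their degrees $j,j'$ are odd divisors of $q+1$, where we put $j'=1$ if $b=0$. Then
\[g=bq+(q-1)(j+j'-2)/2,\qquad i(y)=j+j'\ \text{ for unipotent $y\ne1$.}\]
For $p_0=2$ the divisors of $q+1$ are $q+1$, $(q+1)/3$, or at most $(q+1)/9$. For $p_0=3$ the odd ones are $(q+1)/4$ or at most $(q+1)/20$.

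Suppose that $p\ne p_0$. Then $U$ acts with cyclic stabilizers on the fixed points of $1\ne y\in U$, so $q/p_0$ divides $j+j'$. By the list of divisors this forces $q=8$ and $\{j,j'\}=\{1,3\}$ or $\{3,9\}$. So $g\in\{7,15,43\}$, which is (d).

Now let $p=p_0$. The unipotent elements have total mass $w=(p-1)(j+j')/q$, and $w<4/3$ if $p=3$. If $b=1$, then no element of $T\setminus\{1\}$ has a fixed point. So the wild inertia groups are elementary abelian, and $w$ is the sum of their $\delta_\beta$. By Lemma \ref{delta}(b), $p=2$ and $w\in\{1\}\cup[\frac32,2]\cup[\frac52,\infty)$. This forces $q=8$, $\{j,j'\}=\{3,9\}$ and $g=43$.

If $b=0$, then the values of $i$ give one branch point with inertia group $T$ or $B$, and one with inertia group $J$ of index $j$ in $S$ (absent if $J=1$). All other inertia groups are $p$-groups. As $1\ne w<4/3$, they account for mass $0$, or for mass $1$ if $p=2$ and $j=q+1$. In the latter case there is just one of them, of order $2$. They do not account for all of $w$, so the first inertia group is $B$. This is (a)(i).

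\subsubsection{$L=\Sz(q)$}\label{suz}

Write $q=2q_0^2$. There are two complex conjugate characters $\omega,\bar\omega$ of degree $q_0(q-1)$. Their values are $-q_0$ on involutions, $\pm q_0\sqrt{-1}$ on elements of order $4$, $0$ on the split torus, and $\epsilon$ on the torus of order $q+2\epsilon q_0+1$, where $\epsilon=\pm1$.

Every other nontrivial irreducible character has degree at least $(q-1)(q-2q_0+1)$. Its absolute value is at most $2q_0+1$ on involutions and at most $4$ on the other nontrivial elements. So it occurs in $\pi$ if
\[(2q_0+1)\nu+4|H|<(q-1)(q-2q_0+1),\]
where $\nu$ is the number of involutions in $H$. In case (5) this holds because $\nu<q$, $|H|<q^{5/3}$ and $q\ge512$. In case (3) we have $|H|=4\nu$ and $\nu=q+2\epsilon q_0+1$, and it holds for $q\ge32$ (note that $\nu=25$ for $q=32$). For $q=8$ the characters of degree $35,64,65,91$ have multiplicities $2,3,4,3$ in $\pi$.

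So $H^1(Z)$ is a positive multiple of $\omega+\bar\omega$, and $i\ge0$ shows that it equals $\omega+\bar\omega$. Thus $g=q_0(q-1)$ and $|G|>8g^3$. By Henn's theorem (\cite{Henn}, with a revised proof in \cite[\S11.12]{HKT}), a curve of genus $g\ge2$ with more than $8g^3$ automorphisms is hyperelliptic, a Hermitian curve, or a Suzuki curve in characteristic $2$. Only the last admits $\Sz(q)$.

On the Suzuki curve, $Z/H$ has genus $0$ if and only if $\sum_H\omega=0$. In case (3) the sum is $q_0(q-1)+\epsilon(\nu-1)-q_0\nu=0$. In case (5) it differs from
\[q_0\bigl(q-1-(s^2+1)(s-1)\bigr)\]
by less than $|H|/2$. The displayed number lies between $0$ and $|H|/2$ for $r=3$, and exceeds $|H|/2$ for $r\ge5$. The sum is a multiple of $|H|$, so it vanishes exactly for $r=3$. This gives (b).

\subsubsection{$L=\PSU_3(q)$ or ${}^2G_2(q)$}\label{uni}

Here $|H|<q^3+1=|G:B|$, so $\St$ occurs in $\pi$ and $Z/B=\PP$. A faithful character of $T$ is visible and $|T|$ is not prime, so we are in case (T) of Lemma \ref{linear}. Thus $p\nmid|T|$, $Z/U=\PP$, and $Z/U\to Z/B$ has two branch points, both totally ramified. By the Schur--Zassenhaus theorem some inertia group $I$, over $\beta_0$ say, contains $T$.

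If $p\ne0,p_0$, then $p$ is odd. The Sylow $p$-subgroups of $G$ are cyclic or $C_3\times C_3$, and an element normalizing a $p$-subgroup induces on it an automorphism of order at most $6$. An element of order $\ell\ge7$ in $T$ has centralizer $T$, so it normalizes no nontrivial $p$-subgroup. Hence in all characteristics we may assume that $I=P\rtimes T\le B$, with $P=1$ unless $p=p_0$.

The two points of $G/B$ fixed by $T$ lie in different $I$-orbits. So both branch points of $Z/U\to Z/B$ lie over $\beta_0$, and the conjugates of elements of $T\setminus\{1\}$ have fixed points only over $\beta_0$. These are the only nontrivial elements on which $\St$ is positive. On $T\setminus\{1\}$ the value of $\St$ is $1$, except that it is $q$ on fewer than $|T|/(q-1)$ elements. So \eqref{h} gives
\begin{equation}\label{st}
0<q^3\kappa=\textstyle\sum\mu\St<2.
\end{equation}

If $p=p_0$, then the wild inertia groups away from $\beta_0$ are $p$-groups. So in every characteristic, Lemma \ref{delta} shows that each $\delta_\beta$ with $\beta\ne\beta_0$ is of the form $1-1/e$, or equals $1$, or is at least $1+5/42$. Their sum $\delta'$ therefore does not lie strictly between $1$ and $1+5/42$. If $P=1$, then $\delta'=1+1/|T|+\kappa$ does lie there, since $|T|\ge21$ and $q\geq8$.

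Hence $p=p_0$ and $|P|\ge q$. By Lemma \ref{delta}(a), $\delta_{\beta_0}>1+2/q^3$, so $\delta'<1$. Thus there is at most one further branch point. Its inertia group $J$ is tame, of order $e\ge1$ say, and semiregular on $G/B$. Since $Z/U=\PP$, the conjugates of $P$ in $B$ generate $U$, so $P=U$ and $I=B$. Now \eqref{st} reads $q^3\kappa=1/e-1/|T|$, that is,
\begin{equation}\label{genus}
2g-2=(q^3+1)(|T|-e)/e.
\end{equation}

\paragraph{The Ree groups.} Here $q=s^r$ with $r\ge5$. The number $e$ is less than $q-1$ and divides $(q+1)/4$ or $q\pm\sqrt{3q}+1$. So $|T|-e\ge\sqrt q$ and $2g>q^{7/2}/e$. Since $Z/U$ and $Z/H$ are rational,
\[2g=\sum_{1\ne y\in U}(i(y)-2)=\sum_{1\ne y\in H}(i(y)-2).\]
The ramification groups are normal in $B$. So $i-2$ is a nonnegative constant on each of the three layers of the central series of $U$. These layers have $q^j(q-1)$ elements, $j=0,1,2$, while $H$ has $(s^3+1)s^j(s-1)$ elements of the same kind. So the unipotent elements of $H$ contribute at most $2g/3$.

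There are fewer than $s^4$ involutions, each with $i=q+1$, and they contribute less than $q^2<q^3/e$. Elements conjugate into $J$ have $i\le|N_G(\langle y\rangle)|/e\le12q/e$, and contribute less than $12s^7q/e<q^3/e$. All other elements have $i\le2$. Thus $2g<3q^3/e$, a contradiction.

\paragraph{The unitary groups.} Let $S$ be a Singer torus of $G$. For each character $\phi$ of $S$ with $\phi^3\ne1$ there is an irreducible character $\chi_\phi$ of degree $(q+1)^2(q-1)$. Its values are $-(q+1)$ on transvections, $-1$ on the other nontrivial unipotent elements, $-(\phi+\phi^{q^2}+\phi^{q^4})$ on $S\setminus\{1\}$, and $0$ on the remaining nontrivial classes. It occurs in $\pi$: in case (5) because $|H|<q^2-1$, and in case (4) with multiplicity $(q-4)/2$.

So $\sum\mu\chi_\phi=\kappa\chi_\phi(1)$ is positive and independent of $\phi$. The contribution of $\beta_0$ is negative and independent of $\phi$. Hence $1\ne J\le S$ up to conjugacy. The contribution of $J$ is $3/e-3$ if $\phi$ is trivial on $J$, and $3/e$ otherwise. Comparison with a faithful $\phi$ shows that $|S:J|$ divides $3$. If the index were $3$, then $Z/L\to Z/G$ would be a tame cubic cover with one branch point. So $J=S$, and \eqref{genus} gives $g=q(q-1)/2$. By Henn's theorem, $Z$ is the Hermitian curve.

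Let $\omega_q=2-i$ be the character of $\PGU_3(q)$ on $H^1$ of this curve, see \cite[Theorem 2.7]{MZ1}. It is $1-q$ on homologies, $-q$ on transvections, $0$ on regular unipotent elements, and $1$ on elements which are neither semisimple nor unipotent. On regular elements of the tori of orders $(q+1)^2$, $q^2-1$, $q^2-q+1$ it is $2$, $0$, $-1$.

In case (4), $H$ contains $q-2$ homologies, $3(q+1)$ transvections, $(q+1)(q-2)$ elements with value $1$, and $q^2+q+2$ with value $2$. So $\sum_H\omega_q=0$, and $Z/H$ is rational. This is (c)(i).

In case (5), $r$ is prime to $6$, so each element of $H$ is of the same kind in $\PGU_3(s)$ as in $\PGU_3(q)$. Since $\sum_H\omega_s=0$, we get
\[\textstyle\sum_H\omega_q=\sum_H(\omega_q-\omega_s)=(q-s)(q+s-1-\nu),\]
where $\nu$ counts the homologies and transvections in $H$. The group $\PGU_3(s)$ has $s^3(s^2-s+1)+(s^3+1)(s-1)=s^5+s-1$ of these, and is generated by them. So $Z/H$ is rational if and only if $r=5$ and $H=\PGU_3(s)$. This is (c)(ii).

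\subsection{Product action}

The following completes the proof of Theorem \ref{main}.

\begin{Proposition}\label{prod}
We have $u=1$.
\end{Proposition}

Case (2) needs a lower bound for $\kappa$.

\begin{Lemma}\label{low}
Let $L=\PSL_2(q)$ with $q=p_0^a$ an odd square, and put $\kappa_0=2/(aq(q+1))$. Let $\Gamma$ act faithfully on a curve $Z$.
\begin{itemize}
\item[(a)] If $L\le\Gamma\le\Aut(L)$ and $g>0$, then $g\ge q$, and so $\kappa\ge\kappa_0$.
\item[(b)] If $L^2\le\Gamma\le\Aut(L)^2$, then $\kappa\ge\kappa_0$. If $\Gamma=L^2$, then $\kappa\ge2\kappa_0$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) All characters of $L$ are orthogonal. So $H^1(Z)=2\psi$ on $L$, where $\psi$ is rational and $\psi(y)\le1$ for $y\ne1$. If $g<q$, then $\psi$ has just one nontrivial constituent, of degree $(q+1)/2$ or $q-1$. The former takes the value $(1+\sqrt q)/2>1$. The latter is irrational, as $(q+1)/2$ is prime to $6$.

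(b) Let $\Gamma_1,\Gamma_2$ be the two projections of $\Gamma$, with $|\Gamma_1|\ge|\Gamma_2|$, and let $Z_1,Z_2$ be their curves. By (a) we may assume that both curves are $\PP$. Then $p=p_0$, $\Gamma_i\le\PGL_2(q)$, and $Z_i\to Z/\Gamma$ has one wild branch point, with fiber $\PP(\FF_q)$.

The cover $Z\to Z_1$ is ramified. If it is branched outside $\PP(\FF_q)$, then it has at least $q^2-q$ branch points. If not, then the two wild branch points coincide. By Abhyankar's lemma $Z\to Z_1$ is then wildly ramified over all $q+1$ points of $\PP(\FF_q)$. In both cases $\kappa\ge(q-1)/|\Gamma_1|$, which suffices because $a\ge2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prod}]
Suppose that $u>1$. If $G$ is transitive on the coordinates, then we may assume that $x$ fixes the first one. So Proposition \ref{inner} applies to the group induced on $\Delta$ by the stabilizer of a coordinate. If $G$ is intransitive, there are two coordinates which no element of $G$ interchanges.

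First exclude case (2). Let $S$ be a pair of coordinates, from different orbits if possible. Let $\Gamma$ be the group induced by $G_S$ on $\Delta^2$, and put $\Gamma_0=\Gamma\cap(L^*\times L^*)$. If $\Gamma$ interchanges the two coordinates, then $|\Gamma:\Gamma_0|=2$, and we identify the two copies of $L$ by an element of $\Gamma$.

Take $\theta$ from Lemma \ref{rankone}, and let $j$ be prime to the order of $\theta$ with $j\equiv\pm2$ or $\pm3\pmod\ell$. The character of $L\times L$ induced from $\theta\otimes\theta^j$ is irreducible, with inertia group $\Gamma_0$ in $\Gamma$. So $\theta\otimes\theta^j$ induces irreducibly from the Borel subgroup of $\Gamma_0$ to $\Gamma$. By the proof of Lemma \ref{rankone}, the result occurs in the permutation character on $\Delta^2$, and hence in $\chi_S$. By \eqref{S}, $h(\theta\otimes\theta^j)=0$. The four choices of $j$ contradict Lemmas \ref{linear} and \ref{four}.

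Now consider case (2). We first show that $G$ is not $2$-transitive on the coordinates. Suppose it is. By \eqref{cent}, no member of $xG$ fixes one of the $2u$ unipotent classes of the simple factors. So $G$ has two orbits on these classes, each containing one class from each factor, and $xG$ interchanges them. Choose $y\in xG$ interchanging two factors. Then $y^2$ fixes their unipotent classes. After multiplying $y$ by an element of the first factor, $y^2$ centralizes a unipotent element $l\neq1$ of that factor. So $y$ centralizes $ll^y$, contrary to \eqref{cent}.

Hence either some pair of coordinates is not interchanged by $G$, or $G$ is transitive on the coordinates but not on their unordered pairs. In the latter case there is a triple whose three pairs are not all in one orbit. So there is a set $S=S_1\sqcup S_2$ with both parts invariant under $G_S$, where $|S_2|=1$ and $|S_1|\in\{1,2\}$, and $|S_1|=2$ only if $G$ is transitive. Let $\Gamma$ be the group induced by $G_S$ on $\Delta^S$. We apply Lemma \ref{compare} with $\chi_i=\chi_{S_i}$.

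The set $\Delta$ is the set of the $q(q+1)/2$ involutions of $L$. A nontrivial automorphism centralizes at most $q$ of them, and at most $(q+1)/2$ if it lies in $\PGL_2(q)$. So we can take
\[\varepsilon=\frac2{(q-1)(q+2)},\qquad\rho=\frac2{q+2},\]
with $\rho_i=\rho/2$ if $\Gamma/N_i\le\PGL_2(q)$ and $\rho_i=\rho$ otherwise. Here we note that $|\chi_1(y)|\le\varepsilon\chi_1(1)$ if $y$ interchanges the two coordinates in $S_1$.

If $|S_1|=2$, then $\Gamma$ contains $L^3$ with index at most $2$, by Proposition \ref{inner}. So in all cases Lemma \ref{low} gives $\kappa\ge\kappa_0$. It also gives $\kappa_i\ge\kappa_0$, unless $\Gamma/N_i\le\PGL_2(q)$ acts on $\PP$, in which case $\kappa_i\ge-2/|L|$.

If $\kappa_i\ge\kappa_0$, the second inequality of Lemma \ref{compare} becomes $q\le4a$. Otherwise the first becomes $(q-1)/a\le2+4/(q-1)$. Both are false, as $q\ge3^a$ and $a\ge2$.
\end{proof}

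\subsection{Affine action}\label{aff}

\begin{proof}[Proof of Theorem \ref{affine}]
No degree in Theorem \ref{main} is a prime power, so $G=V\rtimes H$ with $V$ elementary abelian of order $n$. Put $Z'=Z/V$. A character $\psi\ne1$ of $V$ extends to $VH_\psi$, trivially on its stabilizer $H_\psi$, and this extension induces to a constituent of $\pi$. So Lemma \ref{linear} applies to $\psi$ over $Z'/H_\psi$.

If all $H_\psi$ are trivial, then $g=g(Z')\le1$. This covers $n=\ell$. Let $n=\ell^2$. The group $H$ is completely reducible, and by exceptionality it is intransitive on $V\setminus\{0\}$. So $\ell\nmid|H|$, and $H=1$ if $\ell=2$. We may assume that $\ell\ge7$.

Suppose that $Z\to Z'$ is ramified. After fixing a root of unity, each branch point has a distinguished inertia generator in $V$. These generators are permuted by $H$, and they span $V$ because $A$ is primitive. Each $\psi$ has at most two branch points on $Z'/H_\psi$, so it takes at most two nontrivial values on them. If there were three different generators, this would confine $\psi$ to six of the $\ell+1$ lines. So they form a basis of $V$. Then $H=1$, since otherwise $H$ would have a unique fixed line, contrary to primitivity.

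So let $Z\to Z'$ be unramified. Then every $Z'/H_\psi$ has genus $1$. If some $H_\psi$ is trivial, then $g=1$. Otherwise the dual of $V$ lifts to an irreducible character $\chi$ of $H$ of degree $2$ with $\ell+1$ reflecting lines. That dual embeds in $H^1(Z',\FF_\ell)$, so all Galois conjugates of $\chi$ occur in $H^1(Z')$. Each of them contributes to $h(1_{H_\psi}^H)=2$. If $\chi$ is real, then it is orthogonal and occurs at least twice. So the field of values of $\chi$ is $\mathbb Q$ or imaginary quadratic.

By the list of Shephard and Todd \cite{ST}, the reflections of $H$ generate $G(m,m',2)$ with $m\in\{2,3,4,6\}$, or one of $G_4,G_5,G_8,G_{12}$. Counting reflecting lines, we get $\ell=11$, or $\ell=7$ with $G(6,m',2)$ or $G_5$. For $G(6,m',2)$, the nonzero vectors on the two axes form an orbit invariant under the normalizer, contrary to exceptionality.

It remains to exclude $G_5=\SL_2(3)\times\langle c\rangle$, where $c$ is a scalar of order $3$. This group has index $2$ in its normalizer in $\GL_2(7)$, so it equals $H$. No constituent of $H^1(Z')$ other than $\chi,\bar\chi$ has a nonzero vector fixed by a reflection. This leaves
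\[H^1(Z')=\chi+\bar\chi+m\vartheta+\lambda,\]
where $\vartheta$ is the symplectic character of $\SL_2(3)$ and $\lambda$ is a sum of linear characters. For $y\in Q_8$ of order $4$ we find
\begin{gather*}
i(y)=2-\lambda(1),\qquad i(yc)=2-\lambda(c),\qquad i(y^2)=6+2m-\lambda(1),\\
i(c)=4-2m-\lambda(c),\qquad i(y^2c)=2m-\lambda(c).
\end{gather*}
If $\lambda=0$, then $C_3\times C_3$ acts on $Z'/Q_8=\PP$, so $p=3$. The three cyclic subgroups of order $4$ then have six different fixed points, all fixed by $c$. But $i(c)\le4$.

So $\lambda(1)=2$, and $y$ has no fixed point. Then $i(yc)=0$, so $\lambda(c)=2$, $m=1$ and $i(y^2)=6$. But $Q_8$ permutes the fixed points of $y^2$ in orbits of length $4$, a contradiction.
\end{proof}

\section{Existence results}

\begin{proof}[Proof of Theorem \ref{exist}]
According to whether we are in (a), (b) or (c), let $Z$ be $\PP$, the Suzuki curve $Y^q+Y=X^{q_0}(X^q+X)$, or the Hermitian curve $X^{q+1}+Y^{q+1}+1=0$. Let $G=L$, except that $G=\PGU_3(q)$ in (c)(ii), and let $H$ be as in Theorem \ref{main}. The curve $Z/H$ has genus $0$, by L\"uroth's theorem in (a), and by Sections \ref{suz} and \ref{uni} otherwise.

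There is an automorphism $x$ of $G$ which normalizes $H$ and for which $xG$ is exceptional on $G/H$. Outside (c)(ii) this is part of \cite[Theorems 3.29 and 3.30]{GMS}.

In (c)(ii) let $x$ be the $p$th power map on matrix entries. By Lang's theorem, the centralizer in $G$ of any member of $xG$ embeds in $\PGL_3(p)$. So its order is prime to $5$. By \cite[Theorem 3.6]{GMS}, this implies that $xG$ is exceptional on the cosets of the centralizer of the $5$-part of $x$. That centralizer lies in $H$, so every member of $xG$ has a fixed point on $G/H$.

In all cases $\langle G,x\rangle$ is primitive on $G/H$. Indeed $H$ is maximal in $G$, except for $q=9$, where $\langle G,x\rangle=M_{10}$ is primitive of degree $45$.

The curve $Z$ is defined over $\FF_p$ and admits $L^*$, on which the Frobenius acts as a generator of $\Phi$. Since $\Aut(L)=L^*\Phi$, the automorphism $x$ is induced by the Frobenius of a twist of $Z$ over some finite field $K$. Hence $Z/H\to Z/G$ descends to $K$. Curves of genus $0$ over a finite field are projective lines, so we obtain $f\in K(X)$. Its geometric and arithmetic monodromy groups are $G$ and $\langle G,x\rangle$. Thus $f$ is indecomposable and exceptional.
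\end{proof}

\end{document}
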